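\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ainf}{\mathbf{A}_{\mathrm{inf}}}
\newcommand{\Bdr}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\Brig}{\widetilde{\mathbf{B}}^+_{\mathrm{rig}}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\cyc}{\mathrm{cyc}}
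\newcommand{\LT}{\mathrm{LT}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{A Hodge decomposition for Lubin--Tate Iwasawa cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F80, 11R23, 11S25}
\keywords{Iwasawa cohomology, Lubin--Tate extensions, analytic cohomology}

\begin{abstract}
Let $p$ be odd and let $L/\QQ_p$ be unramified of degree $d$. We show that the Iwasawa cohomology of any $n$-dimensional $p$-adic representation along a Lubin--Tate tower of $L$ splits into $d$ summands of rank $n$. The splitting holds on a $d$-dimensional region of weight space which contains all locally algebraic characters of large conductor. The summands interpolate $L$-analytic cohomology and the components of the Bloch--Kato maps. As applications we obtain $d$-variable regulator maps, and two-variable signed $p$-adic $L$-functions and main conjectures on this region for CM elliptic curves at inert primes.
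\end{abstract}

\maketitle

\section{Introduction}
Let $p$ be an odd prime, let $L/\QQ_p$ be unramified of degree $d$ with Frobenius $\sigma$, and let $\chi_{\LT}\colon G_L\to o_L^\times$ be the Lubin--Tate character of a uniformiser $\pi$. Write $\Gamma\cong\ZZ_p^d$ for the maximal pro-$p$ quotient of the Galois group of the Lubin--Tate tower. Fix a finite extension $E/L$ with uniformiser $\varpi$, put $\Lambda=o_E\llbracket\Gamma\rrbracket$, and let $\kappa\colon G_L\to\Lambda^\times$ be the tautological character. If $T$ is a stable lattice in an $n$-dimensional $E$-linear representation $V$ of $G_L$, then
$$H^1_{\Iw}(T)=H^1(G_L,\Lambda(\kappa)\otimes_{o_E}T)$$
has rank $dn$ over $\Lambda$. It interpolates the groups $H^1(G_L,V(\chi))$ as $\chi$ runs through the $d$-dimensional space $\cW$ of characters of $\Gamma$.

For $d=1$ this module is controlled by a $(\varphi,\Gamma)$-module over the Robba ring. For $d>1$ Berger \cite{Ber16} attaches such a module $M$ to every $L$-analytic $V$, but its cohomology is not Galois cohomology. Steingart \cite{Ste23} showed that the continuous cohomology of $M$ has the wrong Euler characteristic, and pointed out that $M^{\Psi=1}$ is supported on the curve $\mathfrak X\subset\cW$ of $L$-analytic characters. It is now known that the analytic cohomology of $M$ has Euler characteristic $-n$ \cite{Ste25} and that $M^{\Psi=1}$ has rank $n$ \cite{SS}. So the analytic theory accounts for $n$ of the $dn$ dimensions, along a curve, and for special $V$. The $p$-adic $L$-function of \cite{ST} and the Perrin-Riou maps of \cite{BF,SV} live on the same curve.

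A second partial description is known for $d=2$. Rubin \cite{Rub87} conjectured, and Burungale, Kobayashi and Ota \cite{BKO} proved, that the twisted local units split into two signed summands along the anticyclotomic line. This was extended in \cite{BKNO} to symplectic self-dual families of rank two representations of $G_{\QQ_p}$. There the summands are the two isotropic lines of the Tate pairing, a description which requires self-duality.

We show that near the boundary of $\cW$ both descriptions come from one decomposition, which exists in all $d$ variables and for every $V$. We have $\Lambda=o_E\llbracket Y_0,\dots,Y_{d-1}\rrbracket$ with one coordinate $Y_j$ for each embedding $\sigma^j$, see \eqref{eq:kappa}. Put
$$\cU_N=\{\chi\in\cW : |\varpi|^{1/N}\le|Y_0(\chi)|=\dots=|Y_{d-1}(\chi)|<1\}.$$
This region contains every locally algebraic character of sufficiently large conductor, whatever its Hodge--Tate weights. In Section \ref{sec:weight} we define a flat $\Lambda$-algebra $\Lambda_N$. It is a noetherian factorial domain in which $p$ is not inverted, and its elements define analytic functions on $\cU_N$.

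\begin{thm}\label{thm:A}
For every $T$ and all sufficiently large $N$ there is a decomposition
$$\Lambda_N\otimes_\Lambda H^1_{\Iw}(T)=\bigoplus_{i=1}^d\cH_i(T)$$
into projective $\Lambda_N$-modules of rank $n$. It is functorial in $T$ and compatible with increasing $N$. For $i\ne i'$ the summands $\cH_i(T)$ and $\cH_{i'}(T^*(1))$ are orthogonal under the Tate pairing.
\end{thm}

The summands correspond to the embeddings of $L$, but the correspondence rotates with the conductor. Each $\chi\in\cU_N$ has an integer \emph{level} $c$ (Section \ref{sec:fibres}). If $\chi$ is locally algebraic, then $p^c$ is the order of its finite part. For $W=V(\chi)$ let $H^1_{\sigma^j}(W)$ be the fibre at $\chi$ of $\cH_i(T)$, where $i\equiv j+c\bmod d$. Thus
$$H^1(G_L,W)=\bigoplus_{j\in\ZZ/d}H^1_{\sigma^j}(W).$$
Put $D_j(W)=(\Bdr\otimes_{L,\sigma^j}W)^{G_L}$, and give $\QQ_p(1)$ the Hodge--Tate weight $1$.

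\begin{thm}\label{thm:B}
Let $\chi\in\cU_N$ and $W=V(\chi)$.
\begin{enumerate}[(i)]
\item For every $k\ge1$ the map $H^1(G_L,W)\to H^1(G_L,\Bdr^+/t^k\otimes_{L,\sigma^j}W)$ is surjective on $H^1_{\sigma^j}(W)$ and zero on the other summands.
\item If $W$ is $L$-analytic, then $H^1_{an}(W)=H^1_{\id}(W)$.
\item If $W$ is de Rham, then the Bloch--Kato maps give exact sequences
$$0\to D_j(W)/\Fil^0\xrightarrow{\exp}H^1_{\sigma^j}(W)\xrightarrow{\exp^*}\Fil^0D_j(W)\to0.$$
If moreover the weights of $W$ at $\sigma^j$ are positive for $j$ in a subset $J\subset\ZZ/d$ and non-positive for $j\notin J$, then $H^1_f(G_L,W)=\bigoplus_{j\in J}H^1_{\sigma^j}(W)$.
\end{enumerate}
\end{thm}

Hence Bloch--Kato conditions with mixed signs of weights vary in $d$-dimensional families, although no subrepresentation induces them. The components $\exp_j^*$ of the dual exponential can be interpolated as well. Let $\omega\colon G_L\to o_E^\times$ have finite order and choose a basis $\mathbf e_i$ of the free module $\cH_i(\omega)$. For $\chi\in\cU_N$ locally algebraic of level $c$ put $\Omega_i(\chi)=\exp^*_{i-c}(\mathbf e_{i,\chi})\in D_{i-c}(\omega\chi)$. By Theorem \ref{thm:B} this period is non-zero whenever the weight of $\chi$ at $\sigma^{i-c}$ is non-positive.

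\begin{thm}\label{thm:C}
Let $V$ be crystalline with non-negative weights and let $N$ be large. For $1\le i\le d$ there is a $\Lambda$-linear map $\mathcal L_i\colon H^1_{\Iw}(T(\omega))\to\cO(\cU_N)\otimes_ED_0(V)$ such that
$$\exp^*_{i-c}(x_\chi)=\Omega_i(\chi)\otimes\varphi^{i-c}\bigl(\mathcal L_i(x)(\chi)\bigr)$$
for all $x$ and all locally algebraic $\chi\in\cU_N$, where $c$ is the level of $\chi$.
\end{thm}

Neither $V$ nor $\chi$ is assumed to be $L$-analytic. For towers which are abelian over $\QQ_p$, regulators in two variables are due to Loeffler and Zerbes \cite{LZ}. For a CM elliptic curve and an inert prime, projecting elliptic units to the two summands gives two $p$-adic $L$-functions in $\Lambda_N$. We deduce a main conjecture for each of them from \cite{Rub91} (Corollary \ref{cor:CM}).

Some restriction on $\chi$ is necessary, since the summands do not extend to $\cW$ in general (Proposition \ref{prop:noext}). As in Rubin's anticyclotomic theory, the periods $\Omega_i(\chi)$ depend on a choice of basis, and we give no closed formula for them. We do not treat $p=2$ or ramified $L$.

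To prove Theorem \ref{thm:A} we cut the Fargues--Fontaine curve of $L$ into $d$ annuli. We show that, after twisting by $\kappa$, the period rings of the $d$ separating circles have no Galois cohomology (Theorem \ref{thm:vanishing}). The reason is that on each circle $\kappa$ is close to a cyclotomic character: an Artin--Schreier element from the second layer of the Lubin--Tate tower cancels the other $d-1$ directions. We use the Tate--Sen method \cite{Tat,BC} and the description of cohomology by annuli from \cite{KL}. The idea of including the characteristic $p$ boundary of weight space comes from \cite{AIP,Bel}. The ring $\Lambda_N/\varpi$ appears for other purposes in \cite{BHHMS}, and cyclotomic $p$-adic $L$-functions defined only near highly ramified characters appear in \cite{RJ}.

\section{Preliminaries on weight space and period rings}
We write $G=G_L$, $o=o_L$ and $q=p^d$. The residue field of $E$ is $k_E$, and $v_p(p)=1$. All group cohomology is continuous.

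\subsection{The boundary of weight space}\label{sec:weight}
The homomorphism $\ell=p^{-1}\log\chi_{\LT}$ identifies $\Gamma$ with $o$. Choose a $\ZZ_p$-basis $(a_k)$ of $o$, with dual basis $(a_k^*)$ for the trace form, and let $\gamma_k\in\Gamma$ correspond to $a_k$. For $j\in\ZZ/d$ put $Y_j=\sum_k\sigma^j(a_k^*)(\gamma_k-1)$. Then $\gamma_k-1=\sum_j\sigma^j(a_k)Y_j$, so the $Y_j$ are coordinates on $\Lambda$, and
\begin{equation}\label{eq:kappa}
\kappa(g)\equiv1+\sum_j\sigma^j(\ell(g))Y_j\mod(Y_0,\dots,Y_{d-1})^2.
\end{equation}
Changing the embedding $L\subset E$ permutes the $Y_j$.

Put $\langle\chi_{\LT}\rangle=\exp(p\ell)$. A character is \emph{locally algebraic} if it has the form $\chi=\chi_0\prod_j(\sigma^j\langle\chi_{\LT}\rangle)^{k_j}$ with $k_j\in\ZZ$ and $\chi_0$ of finite order. If $\chi_0$ has order $p^c>1$, then $\chi_0=\zeta_{p^c}^{\Tr(b\ell)}$ with $b\in o^\times$, and
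\begin{equation}\label{eq:torsion}
Y_j(\chi)\equiv\sigma^j(b)(\zeta_{p^c}-1)\mod(\zeta_{p^c}-1)^2.
\end{equation}
So $\chi\in\cU_N$ as soon as $c$ is large in terms of $N$.

By a \emph{valuation} on a ring we mean a function $v$ to $\mathbb R\cup\{\infty\}$ with $v(0)=\infty$, $v(1)=0$, $v(a-b)\ge\min(v(a),v(b))$ and $v(ab)\ge v(a)+v(b)$. Throughout, $N\ge q$ is an integer.

\begin{defn}
A \emph{boundary algebra of depth $N$} is a commutative $\Lambda$-algebra $A$, separated and complete for a valuation $v$, such that $v(\Lambda)\ge0$, $v(\varpi)\ge N$, and each $Y_j$ is a unit with $v(Y_j^{\pm1})=\pm1$. Morphisms are $\Lambda$-algebra maps which do not decrease $v$. We put $T_A=A(\kappa)\otimes_{o_E}T$.
\end{defn}

We shall use the following examples.
\begin{enumerate}[(a)]
\item A finite extension $E'/E$ with an $E'$-valued $\chi\in\cU_N$, where $v=v_p/v_p(Y_0(\chi))$.
\item The ring of functions on the affinoid $\cU_N\cap\{|Y_0|\le|\varpi|^{1/N'}\}$, for $N'>N$, where $v$ is the infimum over its points of the valuations in (a).
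\item The field $F=k_E(\!(Y)\!)$, with $Y_j\mapsto Y$ for all $j$. It has every depth.
\item The quotient of a boundary algebra by a maximal ideal (which is closed), with the quotient valuation.
\item The twist $A^\iota$ of a boundary algebra by the inversion of $\Gamma$. Here $(T^*(1))_{A^\iota}=\operatorname{Hom}_A(T_A,A(1))$.
\end{enumerate}
Finally, let $\Lambda_N^+$ be the $Y_0$-adic completion of
$$R=\Lambda[w,u_1^{\pm1},\dots,u_{d-1}^{\pm1}]/(Y_0^Nw-\varpi,\ Y_0u_1-Y_1,\dots,Y_0u_{d-1}-Y_{d-1}),$$
and put $\Lambda_N=\Lambda_N^+[1/Y_0]$, with the $Y_0$-adic valuation.

\begin{lem}\label{lem:LambdaN}
The ring $\Lambda_N$ is a noetherian factorial domain, flat over $\Lambda$. It is a boundary algebra of depth $N$ and maps to every other one.
\end{lem}
\begin{proof}
The element $Y_0$ followed by the $d$ relations is a regular sequence. Locally along its zero locus the order is irrelevant, so $Y_0$ is not a zero divisor in $R$. We have $R/Y_0=k_E[w,u_1^{\pm1},\dots,u_{d-1}^{\pm1}]$. Hence $\Lambda_N^+$ is a regular domain with trivial Picard group, and so it is factorial. Flatness holds because $R[1/Y_0]=\Lambda[1/(Y_0\cdots Y_{d-1})]$. The rest is clear from the presentation.
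\end{proof}

\begin{lem}\label{lem:perfect}
There is a complex $K^\bullet$ of finite free $\Lambda$-modules in degrees $0,1,2$, of Euler characteristic $-dn$, with quasi-isomorphisms $A\otimes_\Lambda K^\bullet\to C^\bullet(G,T_A)$ which are natural in the boundary algebra $A$.
\end{lem}
\begin{proof}
By \cite[Proposition 1.6.5]{FK} and Tate's Euler characteristic formula there is such a complex for which $M\otimes_\Lambda K^\bullet\to C^\bullet(G,M(\kappa)\otimes T)$ is a quasi-isomorphism for every $\Lambda$-module $M$ of finite length. Let $A^+=\{v\ge0\}$. Each $A^+/Y_0^m$ is a filtered union of modules of finite length, so the same holds for it. Now pass to the limit over $m$ and invert $Y_0$.
\end{proof}

A \emph{Banach module} over a valued ring is a module which is separated and complete for a valuation with $v(am)\ge v(a)+v(m)$. A boundary algebra has a topologically nilpotent unit, so the open mapping theorem holds for its Banach modules. Continuous surjections therefore have continuous set-theoretic sections, and short exact sequences give long exact sequences in continuous cohomology.

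\subsection{Period rings}
Let $o^\flat$ be the ring of integers of $\CC_p^\flat$, with $v^\flat(p^\flat)=1$. Put $\Ainf=W(o^\flat)$, $\varphi_q=\varphi^d$ and $\varepsilon=(1,\zeta_p,\dots)$, and set
$$z=\varepsilon^{1/p}-1,\qquad Z=[\varepsilon^{1/p}]-1,\qquad\text{so that } v^\flat(z)=\tfrac1{p-1}.$$
Let $A$ be a boundary algebra of depth $N$. For $0<\tau<q$ and $f\in A\otimes_o\Ainf[1/Z]$ define
$$v_\tau(f)=\sup\Bigl\{\min_s\bigl(v(a_s)+k_s\tau\bigr) : f=\sum_sa_s\otimes Z^{k_s}x_s\text{ with }x_s\in\Ainf\Bigr\}.$$
For $I=[\tau,\tau']\subset(0,q)$ let $B^I=B_A^I$ be the separated completion for $v_I=\min(v_\tau,v_{\tau'})$. We abbreviate $[\tau,\tau]$ to $[\tau]$. Since $g(Z)/Z\in\ZZ_p\llbracket Z\rrbracket^\times$, the group $G$ acts continuously on $B^I$ by $A$-linear isometries.

Let $x_\alpha\in\Ainf$ lift an $\FF_q$-basis of $o^\flat/z$. Every element of $\Ainf$ is uniquely a sum $\sum_{k\ge0}\sum_\alpha c_{\alpha,k}x_\alpha Z^k$, where the $c_{\alpha,k}\in o$ tend to zero for each fixed $k$; this can be checked modulo $p$. It follows that
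\begin{equation}\label{eq:series}
B^I=\Bigl\{\sum_{\alpha,\,k\in\ZZ}a_{\alpha,k}x_\alpha Z^k : a_{\alpha,k}\in A,\ v(a_{\alpha,k})+k\tau\to\infty\text{ for all }\tau\in I\Bigr\},
\end{equation}
with $v_\tau=\min(v(a_{\alpha,k})+k\tau)$. Indeed, expansion does not decrease valuations, and the finite sums are dense and are expanded isometrically.

\begin{rem}\label{rem:parameter}
Put $X=[z]$. As $X\equiv Z\bmod p$ and $v(p)\ge q>\tau$, both $X/Z$ and $Z/X$ are principal units in the respective completions. So we may replace $Z$ by $X$ without changing $B^I$ or $v_\tau$. Replacing $(X,\tau)$ by $(X^r,r\tau)$ gives a valuation $v'_\tau$ with $v_\tau-r\tau\le v_\tau'\le v_\tau$, because $X^k\in X^{r\lfloor k/r\rfloor}\Ainf$. Consequently $1\otimes\varphi^i$ is a $G$-equivariant isomorphism from $B^{p^iI}$ onto the ring $B^I$ formed with the embedding $\sigma^{-i}\colon L\to E$. In particular $\varphi_q$ is an isometry from $(B^{[q\tau]},v_{q\tau})$ onto $(B^{[\tau]},v'_\tau)$, where $r=q$.
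\end{rem}

From now on we put
$$\tau_i=\tfrac35p^i\quad(0\le i\le d),\qquad I_i=[\tau_{i-1},\tau_i]\quad(1\le i\le d).$$

\begin{prop}\label{prop:exact}
The sequence
\begin{equation}\label{eq:exact}
0\to A\to\bigoplus_{i=1}^dB^{I_i}\xrightarrow{\partial}\bigoplus_{i=0}^{d-1}B^{[\tau_i]}\to0
\end{equation}
with $\partial(f_1,\dots,f_d)=(\varphi_q(f_d)-f_1,\,f_1-f_2,\dots,f_{d-1}-f_d)$ is exact.
\end{prop}
\begin{proof}
Write $\tau=\tau_0$. Splitting the series \eqref{eq:series} into positive and negative parts shows that the last $d-1$ components of $\partial$ form a surjection with kernel $B^{[\tau,q\tau]}$. So we must show that $\varphi_q-1\colon B^{[\tau,q\tau]}\to B^{[\tau]}$ is surjective with kernel $A$.

Use the parameter $X$, and let $S^k$ be the space of series involving only exponents $\ge k$. It is the same space in both rings, and $\varphi_q(S^k)\subset S^{qk}$. Filter the two-term complex by $[S^1\to S^1]\subset[S^{-1}\to S^{-q}]$. We treat the three graded pieces in turn.

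On $S^1$ we have $v_\tau(\varphi_qf)\ge v_{q\tau}(f)\ge v_\tau(f)+(q-1)\tau$. So $\varphi_q-1$ is bijective there.

The middle piece $S^{-1}/S^1\to S^{-q}/S^1$ is the completed base change to $A$ of the second map in
$$0\to o\to X^{-1}\Ainf/X\Ainf\xrightarrow{\varphi_q-1}X^{-q}\Ainf/X\Ainf\to0.$$
These $o$-modules are $p$-adically complete and torsion-free. Modulo $p$ the second map is $x\mapsto x^q-x$ from $z^{-1}o^\flat/zo^\flat$ to $z^{-q}o^\flat/zo^\flat$. It is surjective with kernel $\FF_q$, since $\CC_p^\flat$ is algebraically closed. Hence the sequence is split exact, and the middle piece is surjective with kernel $A$.

The last piece is $B^{[\tau,q\tau]}/S^{-1}\to B^{[\tau]}/S^{-q}$. Its source consists of the series with exponents $k\le-2$, with valuation $v_{q\tau}$. Give the target the valuation induced by $v'_\tau$. By Remark \ref{rem:parameter}, $\varphi_q$ induces a bijective isometry. The map induced by the inclusion raises valuations by at least $q\tau$, because $\lfloor k/q\rfloor\ge k+1$ for $k\le-2$. So the difference is bijective.
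\end{proof}

\subsection{Descent to the cyclotomic tower}
Put $\ell_{\cyc}=p^{-1}\log\chi_{\cyc}$, $H=\ker\ell_{\cyc}$ and $H_0=\ker\chi_{\cyc}$, so that $[H:H_0]=p-1$. Fix $\gamma\in G$ with $\chi_{\cyc}(\gamma)=1+p$. The next lemma is Tate's argument, with the constant that we shall need.

\begin{lem}\label{lem:descent}
Let $\tau=\max I$, and let $M$ be a Banach $B^I$-module with a continuous, isometric, semilinear action of $G$.
\begin{enumerate}[(i)]
\item If $x\in M$ and $v(hx-x)\ge r$ for all $h\in H$, then there is $x'\in M^H$ with $v(x'-x)\ge r-\tau$.
\item The complex $[M^H\xrightarrow{\gamma-1}M^H]$ computes $H^\bullet(G,M)$. In particular $H^2(G,M)=0$.
\item The ring $(B^I)^{H_0}$ is the closure of $A\otimes_o\Ainf^{H_0}[1/Z]$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $H_1\subset H_0$ be open and normal in $H$. Choose $\beta_0\in(\CC_p^\flat)^{H_1}$ with $\Tr_{H_0/H_1}\beta_0=1$. For large $l$ the element $\beta=z\beta_0^{1/p^l}$ lies in $o^\flat$ and has trace $z$. Then $\Tr_{H_0/H_1}[\beta]\in Z+p\Ainf^{H_0}$ is a unit in $B^I$. The element $\alpha=[\beta]/\Tr_{H_0/H_1}[\beta]$ is fixed by $H_1$, has trace $1$, and satisfies $v_I(\alpha)\ge-\tau$. Also $\alpha'=\alpha/(p-1)$ satisfies $\Tr_{H/H_1}\alpha'=1$.

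(i) Choose $H_1$ with $v(hx-x)\ge r+1+\tau$ for $h\in H_1$. Put $x_1=\sum h(\alpha'x)$, summed over representatives of $H/H_1$. Then $v(x_1-x)\ge r-\tau$, and $v(hx_1-x_1)\ge r+1$ for all $h\in H$. Iterate and take the limit.

(ii) Let $M^+=\{v\ge0\}$ and let $b\ge\tau$ be an integer. By (i) the injection $M^{+,H}/Y_0^m\to(M^+/Y_0^m)^H$ has cokernel killed by $Y_0^b$. For every $H_1$ the element $Y_0^b$ is the trace of $Y_0^b\alpha'$, which has non-negative valuation. So $Y_0^b$ kills the higher $H$-cohomology of the discrete module $M^+/Y_0^m$. By the Hochschild--Serre spectral sequence, the cone of
$$C^\bullet(G/H,M^{+,H}/Y_0^m)\to C^\bullet(G,M^+/Y_0^m)$$
has cohomology killed by $Y_0^{2b}$. As $\gamma$ generates $G/H\cong\ZZ_p$, the claim follows on passing to the limit over $m$ and inverting $Y_0$.

(iii) Let $x\in(B^I)^{H_0}$. Approximate it by a finite sum $x_0=\sum a_sZ^{k_s}[y_s]$, where the $y_s\in o^\flat$ are fixed by some $H_1$. Then $\Tr_{H_0/H_1}(\alpha x_0)$ lies in the closure in question. It differs from $x=\Tr_{H_0/H_1}(\alpha x)$ by an element of valuation at least $v_I(x-x_0)-\tau$.
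\end{proof}

\section{A vanishing theorem}
In this section $\tau=\tau_0=3/5$ and $B=B_A^{[\tau]}$, and we write $v$ for $v_\tau$. We compare $\kappa$ with the character
$$\eta\colon G/H\to A^\times,\qquad\eta(g)=(1+Y_0)^{\ell_{\cyc}(g)}.$$

\begin{lem}\label{lem:resolvent}
The operator $\eta(\gamma)\gamma-1$ is bijective on $B^H$, and its inverse lowers valuations by at most $1$.
\end{lem}
\begin{proof}
The operator commutes with $H/H_0$, so it suffices to treat $B^{H_0}$. The elements $(1+z)^a$ with $a\in\ZZ[1/p]\cap[0,1)$ form an $\FF_q$-basis of $(o^\flat)^{H_0}/z$. We may therefore include the elements $(1+Z)^a=[\varepsilon^{a/p}]$ among the $x_\alpha$. By Lemma \ref{lem:descent}(iii) and \eqref{eq:series}, $B^{H_0}$ is the completed orthogonal sum of the spaces $(1+Z)^a\cR$, where $\cR$ is the closure of $A[Z^{\pm1}]$.

Since $\gamma(Z)/Z\equiv1\bmod(p,Z^{p-1})$, the operator $\gamma^k-1$ raises valuations on $\cR$ by at least $2\tau=6/5$, for every $k$. The scalar $\eta(\gamma)-1$ is $Y_0$ times a unit of $\ZZ_p\llbracket Y_0\rrbracket$. So on $\cR$ it is the dominant term of
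$$\eta(\gamma)\gamma-1=(\eta(\gamma)-1)+\eta(\gamma)(\gamma-1).$$
This proves the claim for $a=0$.

Now let $m\ge1$ and $k=p^{m-1}$. The sum of the $(1+Z)^a\cR$ over all $a$ with exact denominator $p^m$ is stable under $\gamma$. For such $a$ the number $u=a((1+p)^k-1)$ lies in $\ZZ_p^\times$. The operator $(\eta(\gamma)\gamma)^k-1$ preserves $(1+Z)^a\cR$ and acts on the coefficient $f\in\cR$ by
$$f\mapsto\eta(\gamma)^k(1+Z)^u\gamma^k(f)-f=uZf+f',\qquad v(f')\ge v(f)+1.$$
As $\tau<1$, it is bijective, with an inverse which lowers valuations by $\tau$. The same bound holds for
$$(\eta(\gamma)\gamma-1)^{-1}=\sum_{s=0}^{k-1}(\eta(\gamma)\gamma)^s\,\bigl((\eta(\gamma)\gamma)^k-1\bigr)^{-1}.$$
The bounds are uniform in $m$, so they pass to the completed sum.
\end{proof}

\begin{lem}\label{lem:AS}
For $1\le j\le d-1$ there is $b_j\in z^{-1}o^\flat$ such that
$$g(b_j)-b_j\equiv\sigma^j(\ell(g))\mod z^2o^\flat\qquad\text{for all }g\in G,$$
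where the right-hand side is read in $\FF_q$.
\end{lem}
\begin{proof}
We may assume $d\ge2$. Use the Lubin--Tate polynomial $\pi X+X^q$, and choose torsion points with $u_1^{q-1}=-\pi$ and $u_2^q+\pi u_2=u_1$. Then $x=u_2/u_1$ satisfies
$$x^q-x=-1/\pi,\qquad v_p(x)=-1/q.$$
Write $\chi_{\LT}(g)=\zeta(1+\pi a)$ with $\zeta^{q-1}=1$. Then $g(u_1)=\zeta u_1$ and $g(u_2)=\zeta(u_2+_{\LT}[a]u_1)$. So $\delta=g(x)-x$ is congruent to $a$ modulo the maximal ideal. Moreover
$$\delta^q-\delta=-\sum_{0<i<q}\binom qix^i\delta^{q-i}.$$
If $q/p$ divides $i$, the $i$-th term has valuation at least $1-(1-1/p)=1/p$. Otherwise $p^2$ divides the binomial coefficient, and the term has valuation at least $1$. Hence $v_p(\delta-a)\ge1/p$, that is,
$$v_p\bigl(g(u_2)u_1-u_2g(u_1)-au_1g(u_1)\bigr)\ge\frac1p+\frac2{q-1}.$$
The right-hand side is less than $1$, since $q\ge9$. Lift $u_1,u_2$ to $\tilde u_1,\tilde u_2\in o^\flat$ along the equivariant isomorphism $o^\flat/p^\flat\cong o_{\CC_p}/p$. The inequality then holds for the lifts. As $\ell(g)\equiv(\pi/p)a\bmod p$, the element $b=(\pi/p)\tilde u_2/\tilde u_1$ satisfies
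$$v^\flat(b)=-1/q,\qquad v^\flat\bigl(g(b)-b-\ell(g)\bigr)\ge1/p.$$
Take $b_j=b^{p^j}$. Then $v^\flat(b_j)\ge-1/p>-v^\flat(z)$, and the error has valuation at least $p^{j-1}\ge1\ge2v^\flat(z)$.
\end{proof}

\begin{lem}\label{lem:straighten}
There is a unit $e\in B$ such that, for all $g\in G$,
$$v\Bigl(\frac{\kappa(g)}{\eta(g)}\,\frac{g(e)}e-1\Bigr)\ge\frac95.$$
\end{lem}
\begin{proof}
Put $\lambda_j=\sigma^j\circ\ell$ for $1\le j\le d-1$, and $\lambda_0=\Tr_{L/\QQ_p}\ell-\ell_{\cyc}$. By \eqref{eq:kappa},
$$\kappa\eta^{-1}=1+Y_0\lambda_0+\sum_{j=1}^{d-1}(Y_j-Y_0)\lambda_j$$
up to terms of valuation at least $2$. By local class field theory $N_{L/\QQ_p}\chi_{\LT}$ and $\chi_{\cyc}$ agree on inertia, so $\lambda_0$ is unramified. Its reduction modulo $p$ is therefore $g\mapsto g(b_0)-b_0$ for some $b_0\in\overline{\FF}_p\subset o^\flat$.

For $0\le j\le d-1$ put $\beta_j=Z^{-1}[zb_j]$, with $b_j$ as in Lemma \ref{lem:AS} for $j\ge1$. Then $g(\beta_j)-\beta_j-\lambda_j(g)$ lies in $Z^2\Ainf+pZ^{-1}\Ainf$, so it has valuation at least $\min(2\tau,N-\tau)\ge1$. Set
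$$w=Y_0\beta_0+\sum_{j=1}^{d-1}(Y_j-Y_0)\beta_j,\qquad\delta_g=g(w)-w.$$
We obtain
$$v(w)\ge1-\tau=\tfrac25,\qquad v(\delta_g)\ge1,\qquad v\bigl(\kappa\eta^{-1}(g)-1-\delta_g\bigr)\ge2.$$
Let $e=1-w+w^2/2$, which is a principal unit. Expanding gives
$$g(e)=e(1-\delta_g)+\tfrac12\delta_gw^2+\tfrac12\delta_g^2.$$
So $g(e)/e=1-\delta_g$ up to terms of valuation at least $9/5$, and the lemma follows.
\end{proof}

The next lemma says that a fixed representation is negligible near the boundary.

\begin{lem}\label{lem:small}
Given $T$ and an integer $m\ge1$, there is an $N$ with the following property. For every $A$ of depth $N$ and every $I\subset[\tau_0,\tau_d]$, the module $B_A^I\otimes_{o_E}T$ has a basis in which each $g\in G$ acts by a matrix $U_g$ with $v_I(U_g-1)\ge m$.
\end{lem}
\begin{proof}
Let $\bar T=T/\varpi$. Fontaine's module $D=(\FF_q(\!(z)\!)^{\mathrm{sep}}\otimes_{\FF_q}\bar T)^{H_0}$ has dimension $n$ over $k_E(\!(z)\!)$. Any basis of it is a basis of $\CC_p^\flat\otimes_{\FF_q}\bar T$ over $\CC_p^\flat\otimes_{\FF_q}k_E$. The compact group $G/H_0\cong\ZZ_p^\times$ stabilises a lattice $D^+\subset D$. Choose a basis $f_1,\dots,f_n$ of $D^+$ in which the action on $D^+/z$ is upper triangular. The diagonal characters are powers $\bar\chi_{\cyc}^{a_s}$.

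Choose $0\le r_1<\dots<r_n<1$ in $p^{-k}\ZZ$, for a large $k$, with $p^kr_s\equiv-a_s\bmod p-1$. Since $g(z)/z\equiv\bar\chi_{\cyc}(g)\bmod z$, every $g$ acts in the basis $(z^{r_s}f_s)$ by a matrix congruent to $1$ modulo $z^{1/p^k}$. Apply a high power of $\varphi_q\otimes1$ to this basis. We get a basis of $\CC_p^\flat\otimes\bar T$ in which all these matrices are congruent to $1$ modulo $z^{2m}$.

Fix a basis of $T$, in which $g$ has matrix $\rho(g)$. Lift the change of basis matrix and its inverse to matrices $P$ and $Q$ over $Z^{-l}\mathbf A_E$, for some $l$, where $\mathbf A_E=o_E\otimes_o\Ainf$. For every $g$ the entries of $Q\rho(g)g(P)-1$ lie in $Z^{2m}\mathbf A_E+\varpi Z^{-2l}\mathbf A_E$. If $N\ge m+2lq$, they have $v_I\ge m$. Taking $g=1$ shows that $P$ is invertible over $B^I$, with $P^{-1}=(QP)^{-1}Q$. Thus $P$ defines the required basis.
\end{proof}

\begin{thm}\label{thm:vanishing}
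For every $T$ there is an $N$ such that
$$H^r(G,B_A^{[\tau_i]}\otimes_AT_A)=0$$
for all boundary algebras $A$ of depth $N$, all $r\ge0$ and all $0\le i\le d-1$.
\end{thm}
\begin{proof}
By Remark \ref{rem:parameter} it suffices to treat $i=0$ for each of the $d$ embeddings $L\to E$. Let $M=B\otimes_AT_A$. By Lemma \ref{lem:straighten} and Lemma \ref{lem:small} with $m=2$, it has a basis in which $g$ acts by $\eta(g)U_g$ with $v(U_g-1)\ge9/5$. Give $M$ the valuation for which this basis is orthonormal. The action is then isometric.

As $\eta$ is trivial on $H$, Lemma \ref{lem:descent}(i) moves each basis vector to an $H$-invariant vector by an amount of valuation at least $9/5-3/5=6/5$. The new vectors are again a basis. They identify $M^H$ with $(B^H)^n$, and $\gamma$ acts as $\eta(\gamma)U\gamma$ for a matrix $U$ over $B^H$ with $v(U-1)\ge6/5$. Now
$$\eta(\gamma)U\gamma-1=(\eta(\gamma)\gamma-1)+\eta(\gamma)(U-1)\gamma$$
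is bijective by Lemma \ref{lem:resolvent} and a geometric series, because $6/5>1$. Lemma \ref{lem:descent}(ii) completes the proof.
\end{proof}

\section{The decomposition}
Fix $N$ such that Theorem \ref{thm:vanishing} holds for $T$ and for $T^*(1)$. Let $A$ have depth $N$. Tensoring \eqref{eq:exact} with $T_A$ and taking cohomology gives isomorphisms
\begin{equation}\label{eq:decomp}
H^r(G,T_A)\xrightarrow{\ \sim\ }\bigoplus_{i=1}^dH^r(G,B^{I_i}\otimes_AT_A).
\end{equation}

\begin{defn}
Let $\cH_i(T)_A\subset H^1(G,T_A)$ be the preimage of the $i$-th summand in \eqref{eq:decomp}. Put $\cH_i(T)=\cH_i(T)_{\Lambda_N}$.
\end{defn}

These submodules are functorial in $T$ and in $A$.

\begin{prop}\label{prop:rank}
The $A$-module $\cH_i(T)_A$ is projective of rank $n$, and $\cH_i(T)_A=A\otimes_{\Lambda_N}\cH_i(T)$.
\end{prop}
\begin{proof}
We have $H^0(G,T_A)\subset H^0(G,B^{[\tau_0]}\otimes T_A)=0$. Also $H^2(G,T_A)=0$, by \eqref{eq:decomp} and Lemma \ref{lem:descent}(ii). The same applies to the quotient of $A$ by any maximal ideal. So all closed fibres of the complex $A\otimes K^\bullet$ of Lemma \ref{lem:perfect} have cohomology only in degree $1$. Hence $H^1(G,T_A)$ is finite projective of rank $dn$ and commutes with base change. The base change isomorphism respects \eqref{eq:decomp}, so each summand is projective and commutes with base change.

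Since $\Lambda_N$ is a domain, we can compute the ranks over $F=k_E(\!(Y)\!)$. This field has every depth, so the above applies over $F$ to every representation.

First let $T=o_E$ be trivial. In $F$ we have $\gamma_k=1+\Tr(a_k)Y$, so $\kappa$ takes values in $\FF_p(\!(Y)\!)$. Let $\phi$ be the automorphism of $F$ which fixes $Y$ and is the $p$-th power map on $k_E$. Then $\phi\otimes\varphi$ gives $G$-equivariant semilinear isomorphisms $B_F^{I_{i+1}}(\kappa)\cong B_F^{I_i}(\kappa)$. The $d$ summands thus have the same dimension, which must be $1$.

Now let $T$ be arbitrary, and put $S=B_F^{I_i}(\kappa)^H$. By the trivial case and Lemma \ref{lem:descent}(ii), $\gamma-1$ is injective on $S$ and its cokernel is a line, spanned by some $s\in S$. So
$$S^n\oplus F^n\to S^n,\qquad(x,a)\mapsto(U\gamma-1)x+as$$
is an isomorphism of Banach spaces for $U=1$. It remains one for every matrix $U$ over $(B_F^{I_i})^H$ which is close enough to $1$. By Lemma \ref{lem:small} with $m$ large and Lemma \ref{lem:descent}(i), $B_F^{I_i}\otimes T$ has an $H$-invariant basis in which $\gamma$ acts by such a matrix $U$. Then $\cH_i(T)_F$ is the cokernel of $U\gamma-1$ on $S^n$, which has dimension $n$.
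\end{proof}

\begin{prop}\label{prop:orth}
For $i\ne i'$ the cup product
$$\cH_i(T)_A\times\cH_{i'}(T^*(1))_{A^\iota}\to H^2(G,A(1))$$
is zero.
\end{prop}
\begin{proof}
Let $x$ and $y$ be cocycles representing classes in the two modules. Over each circle $B^{[\tau_k]}$, Theorem \ref{thm:vanishing} gives unique $0$-cochains $a$ and $b$ with $x=\dd a$ and $y=\dd b$. Over $B^{I_k}$ with $k\ne i$ we have $x=\dd a_k$, and over $B^{I_i}$ we have $y=\dd b_i$. Put $u_k=a_k\cup y$ for $k\ne i$ and $u_i=-x\cup b_i$. Then $\dd u_k=x\cup y$ for all $k$. So the class of $x\cup y$ is the image of the class of $\partial(u_1,\dots,u_d)$ under the connecting map of the Tate twist of \eqref{eq:exact}.

The restriction maps and $\varphi_q$ are equivariant maps of $A$-algebras. By uniqueness they send $a_k$ to $a$ and $b_i$ to $b$. Hence each component of $\partial(u_1,\dots,u_d)$ is either zero or $\pm(a\cup y+x\cup b)=\pm\dd(a\cup b)$. So its class vanishes.
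\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemmas \ref{lem:LambdaN} and \ref{lem:perfect}, $\Lambda_N\otimes_\Lambda H^1_{\Iw}(T)=H^1(G,T_{\Lambda_N})$. Now apply \eqref{eq:decomp} and Propositions \ref{prop:rank} and \ref{prop:orth}.
\end{proof}

\section{Applications}
\subsection{Analytic cohomology and Bloch--Kato groups}\label{sec:fibres}
Let $\chi\in\cU_N$ take values in $E'$. Put $\nu=v_p(Y_0(\chi))$, and regard $E'$ as a boundary algebra with $v=v_p/\nu$. The \emph{level} of $\chi$ is the integer $c$ with
$$\tau_0\le\frac1{p^{c-1}(p-1)\nu}<\tau_1.$$
From $1/\nu\ge N\ge q$ we get $c\ge d$. The middle term is $v_p(\zeta_{p^c}-1)/\nu$. So by \eqref{eq:torsion} a locally algebraic character whose finite part has order $p^c$ has level $c$.

\begin{lem}\label{lem:iota}
Let $1\le i\le d$, $m=c-i$ and $k\ge1$. Then $\varphi^{-m}\colon\Ainf\to\Bdr^+/t^k$ extends to a continuous, $G$-equivariant surjection of $E'$-algebras
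$$\iota_m\colon B_{E'}^{I_i}\to\Bdr^+/t^k\otimes_{L,\sigma^{-m}}E'.$$
\end{lem}
\begin{proof}
The target is a $p$-adic Banach algebra in which $\Ainf$ has bounded image. The image of $Z$ is $\zeta_{p^{m+1}}-1$ times a unipotent element, and the integral powers of a unipotent element are bounded. The number $\tau=v_p(\zeta_{p^{m+1}}-1)/\nu$ lies in $I_i$. So for $x\in\Ainf$ the image of $a\otimes Z^rx$ has $p$-adic valuation at least $\nu(v(a)+r\tau)$ minus a constant. By \eqref{eq:series} the map extends continuously. It is surjective because $\Ainf[1/p]\to\Bdr^+/t^k$ is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(i) Let $i\equiv j+c$ and $m=c-i$, so that $\sigma^{-m}=\sigma^j$. The map $W\to\Bdr^+/t^k\otimes_{L,\sigma^j}W$ factors through $B^{I_i}\otimes W$ via $\iota_m$. On cohomology it therefore kills the other summands of \eqref{eq:decomp}. It is surjective on the $i$-th one because $H^2(G,\ker(\iota_m)\otimes W)=0$ by Lemma \ref{lem:descent}(ii).

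(ii) The group $H^1_{an}(W)$ consists of the classes of $L$-analytic extensions. It agrees with the first analytic cohomology group of the $(\varphi_L,\Gamma_L)$-module of $W$ \cite[\S2.2]{BF}. An extension is $L$-analytic if and only if its class dies in $H^1(G,\CC_p\otimes_{L,\sigma^j}W)$ for all $j\ne0$. These groups have dimension $n$ by \cite{Tat}. So by (i) with $k=1$ they receive $H^1_{\sigma^j}(W)$ isomorphically, and the common kernel is $H^1_{\id}(W)$.

(iii) We use the following facts from \cite[Chapter II, \S1]{Kat93}. Cup product with $\log\chi_{\cyc}$ identifies $\Fil^0D_j(W)$ with $H^1(G,\Bdr^+/t^k\otimes_{L,\sigma^j}W)$ for large $k$. Under this identification the map in (i) is $\exp_j^*$. Up to sign, $\exp^*$ is the transpose of the exponential of $W^*(1)$, and its kernel is $H^1_g(G,W)$.

By (i), $\exp^*$ maps $H^1_{\sigma^j}(W)$ onto $\Fil^0D_j(W)$. Apply this also to $W^*(1)$, noting that $\chi^{-1}$ has level $c$. By transposition $\exp$ is injective on $D_j(W)/\Fil^0$, and its image annihilates $H^1_{\sigma^{j'}}(W^*(1))$ for all $j'\ne j$. By Proposition \ref{prop:orth} and Tate duality, this image lies in $H^1_{\sigma^j}(W)$. Since $\exp^*\circ\exp=0$ and $\dim H^1_{\sigma^j}(W)=n=\dim D_j(W)$, the sequence is exact. Summing over $j$ gives $H^1_e=H^1_g$. So $H^1_f$ is the image of $\exp$, which gives the last assertion.
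\end{proof}

\subsection{Regulators}
\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\mathbf A_{\max}$ be the $p$-adic completion of $\Ainf[[p^\flat]/p]$, and put $\Brig=\bigcap_l\varphi^l(\mathbf A_{\max})[1/p]$. The weights of $V^*$ are non-positive, so $D_{\mathrm{cris}}(V^*)=(\Brig\otimes V^*)^G$ \cite[\S3]{Ber02}. Dually,
$$V\subset\Brig\otimes_LD_{\mathrm{cris}}(V)=\bigoplus_j\Brig\otimes_LD_j(V).$$
Write $y=\sum_jy_j$ for $y\in V$. The operator $\varphi\otimes\varphi$ fixes $y$, and $\varphi(D_j(V))=D_{j+1}(V)$. Hence
\begin{equation}\label{eq:components}
y_{-m}=(\varphi^{-m}\otimes\varphi^{-m})(y_0).
\end{equation}

Let $A$ be an affinoid algebra as in example (b) of Section \ref{sec:weight}. Then $p$ is invertible in $A$, and $[p^\flat]^{p^l}/p$ has non-negative valuation in $B_A^{I_i}$ for large $l$. So $\Ainf\to B_A^{I_i}$ extends continuously to $\varphi^l(\mathbf A_{\max})$. This gives an equivariant map $\Brig\to B_A^{I_i}$. Thus $y\mapsto y_0$ induces an equivariant $B_A^{I_i}$-linear map
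\begin{equation}\label{eq:periodmap}
B_A^{I_i}(\kappa\omega)\otimes_EV\to B_A^{I_i}(\kappa\omega)\otimes_ED_0(V).
\end{equation}
On $H^1$ we obtain $\cH_i(T(\omega))_A\to A\mathbf e_i\otimes_ED_0(V)$. Here $\cH_i(\omega)$ is free because $\Lambda_N$ is factorial. Define $\mathcal L_i(x)$ by projecting $x$ to $\cH_i(T(\omega))_A$, applying this map, and taking the coefficient of $\mathbf e_i$. These maps are compatible as the affinoid grows, so they glue over $\cU_N$.

Now specialise at $\chi$, and put $m=c-i$ and $j=-m$. The composite of $\Brig\to B_{E'}^{I_i}$ with $\iota_m$ is $\varphi^{-m}$. Indeed both maps are continuous on $\varphi^l(\mathbf A_{\max})$ for large $l\ge m$, and they agree on a dense subring. By \eqref{eq:components}, the composite of \eqref{eq:periodmap} with $\iota_m\otimes\varphi^{-m}$ restricts on $V(\omega\chi)$ to the comparison map $y\mapsto y_j$. So the comparison map sends $x_\chi$ to
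$$\iota_m(\mathbf e_{i,\chi})\otimes\varphi^{-m}\bigl(\mathcal L_i(x)(\chi)\bigr)\in H^1\bigl(G,\Bdr^+/t^k\otimes_{L,\sigma^j}E'(\omega\chi)\bigr)\otimes_ED_j(V).$$
The $\Bdr^+$-linear extension of the comparison map commutes with cup product by $\log\chi_{\cyc}$. On invariants it is the inclusion $\Fil^0D_j(V(\omega\chi))\subset D_j(\omega\chi)\otimes_ED_j(V)$. For large $k$ the description of $\exp^*$ recalled above now gives the formula.
\end{proof}

\subsection{Elliptic units}
Let $\mathsf E/\QQ$ be an elliptic curve with complex multiplication by the ring of integers of $\mathcal K$, and let $\psi$ be its Hecke character. Let $p\ge5$ be a prime of good reduction which is inert in $\mathcal K$. Take $L=E=\mathcal K_p$ and $\pi=-p$, so that $d=2$. The tower $\mathcal K(\mathsf E[p^\infty])/\mathcal K$ is totally ramified at $p$, and its completion is the Lubin--Tate tower. Let $\omega=\chi_{\LT}\langle\chi_{\LT}\rangle^{-1}$.

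Along this tower, consider the limits $\mathcal C\subset\mathcal E\subset\mathsf U$ of the elliptic, global and local units, the limit $\mathcal A$ of the $p$-class groups, and the Galois group $\mathcal X$ of the maximal abelian pro-$p$ extension unramified outside $p$. We extend scalars to $o$ and keep the same letters for the $\omega$-eigenspaces of the torsion subgroup of the Galois group. We let $\Gamma$ act through the inverse of the natural action. Then Kummer theory gives $\mathsf U=H^1_{\Iw}(T)$ for $T=o(1)(\omega^{-1})$.

We need three known results.
\begin{enumerate}[(a)]
\item The module $\mathcal C$ is free of rank one, with a generator $\xi$ \cite[\S5]{PR}. Class field theory gives an exact sequence $0\to\mathcal E\to\mathsf U\to\mathcal X\to\mathcal A\to0$.
\item The modules $\mathcal E/\mathcal C$ and $\mathcal A$ are torsion and have the same characteristic ideal \cite[Theorem 4.1]{Rub91}.
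\item Let $r\ge3$ with $r\equiv1\bmod q-1$. There is an element of $\mathcal E$ whose dual exponential at $\chi_0\langle\chi_{\LT}\rangle^{-r}$, for every $\chi_0$ of finite order, is a non-zero multiple of the value at $s=r$ of the $L$-function of the corresponding twist of $\bar\psi^r$ \cite[Proposition 15.9]{Kat04}.
\end{enumerate}
Choose bases $\mathbf e_1,\mathbf e_2$ of $\cH_1(T),\cH_2(T)$. Define $\mathscr L_1,\mathscr L_2\in\Lambda_N$ and signed Selmer modules $\mathcal X_1,\mathcal X_2$ by
$$\xi=\mathscr L_1\mathbf e_1+\mathscr L_2\mathbf e_2,\qquad\mathcal X_i=\operatorname{coker}\bigl(\cH_{3-i}(T)\to\Lambda_N\otimes_\Lambda\mathcal X\bigr).$$

\begin{cor}\label{cor:CM}
Let $i\in\{1,2\}$.
\begin{enumerate}[(i)]
\item For every locally algebraic $\chi\in\cU_N$, of level $c$,
$$\exp^*_{i-c}(\xi_\chi)=\mathscr L_i(\chi)\exp^*_{i-c}(\mathbf e_{i,\chi}).$$
The last factor is non-zero if $V(\chi)$ has non-positive weight at $\sigma^{i-c}$.
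\item We have $\mathscr L_i\ne0$, and $\mathcal X_i$ is a torsion $\Lambda_N$-module with characteristic ideal $(\mathscr L_i)$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) follows from Theorem \ref{thm:B}(iii).

For (ii), note that the $L$-values in (c) are non-zero, as their Euler products converge absolutely. At these characters $V(\chi)$ has weights $1-r$ at $\id$ and $1$ at $\sigma$. So $\exp^*$ factors through the summand of index congruent to $c$. Both parities of $c$ occur, so $\mathcal E$ has non-zero projection to each $\cH_i(T)$. By (a) and (b), $\Lambda_N\otimes\mathcal E$ has rank one, and it is torsion-free because it embeds in $\Lambda_N\otimes\mathsf U$. Hence each projection is injective on it, and $\mathscr L_i\ne0$. From (a) and flatness we get an exact sequence
$$0\to\Lambda_N\otimes\mathcal E/\mathcal C\to\Lambda_N/(\mathscr L_i)\to\mathcal X_i\to\Lambda_N\otimes\mathcal A\to0.$$
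Characteristic ideals commute with flat base change between noetherian factorial domains, so (b) gives the claim.
\end{proof}

\begin{rem}
Let $\chi=\chi_0\langle\chi_{\LT}\rangle^{-1}$ with $\chi_0$ anticyclotomic of large order $p^c$. The kernel of $\exp^*$ at $\chi$ is the fibre of the summand of index congruent to $c+1$. Rubin's two submodules are cut out by these kernels, with $c$ of a fixed parity. On the anticyclotomic annulus an element of $\Lambda_N$ is bounded, so it vanishes if it has infinitely many zeros. Therefore $\cH_1(T)$ and $\cH_2(T)$ restrict on this annulus to the two summands of \cite{Rub87,BKO}.
\end{rem}

\subsection{The summands do not extend}
Let $\mathscr H$ be the coherent sheaf on $\cW$ attached to $H^1_{\Iw}(o_E)$.

\begin{prop}\label{prop:noext}
If $d\ge2$, then no coherent subsheaf of $\mathscr H$ restricts to $\cH_i(o_E)$ on $\cU_N$.
\end{prop}
\begin{proof}
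The $L$-analytic characters form a smooth connected curve $\mathfrak X\subset\cW$ containing all characters of finite order \cite{ST}. Let $S\subset\mathfrak X$ be an affinoid. The Sen operator of $\CC_p\widehat\otimes_{L,\sigma}\cO(S)(\kappa)$ vanishes at every point, and hence vanishes. By Sen theory in families \cite{BC} and finite Galois descent, this module is $\CC_p\widehat\otimes P$ for an invertible $\cO(S)$-module $P$ with trivial action. By \cite{Tat} its $H^1$ is $P$, compatibly with specialisation. We obtain a line bundle $\mathcal P$ on $\mathfrak X$ and a map $\mathscr H|_{\mathfrak X}\to\mathcal P$. Its fibres over $\cU_N$ are the maps of Theorem \ref{thm:B}(i) for $j=k=1$.

Let $s$ be a global section of $\mathscr H$ which lies in $\cH_i(o_E)$ over $\cU_N$. Its image in $\mathcal P$ vanishes near every character of large finite order $p^c$ with $c\not\equiv i-1\bmod d$. So this image vanishes identically. At a character $\chi$ of large order $p^c$ with $c\equiv i-1$, the fibre of $\cH_i(o_E)$ maps isomorphically to that of $\mathcal P$. Hence $s(\chi)=0$. So such sections do not generate $\cH_i(o_E)$ at $\chi$. But every coherent sheaf on the open polydisc $\cW$ is generated by its global sections.
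\end{proof}

\end{document}
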